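\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Gr}{\mathsf{G}}
\newcommand{\Mk}{\mathsf{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Dens}{\operatorname{Dens}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\title{Random walks on discrete groups and the discrete series}
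\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every cocompact lattice carries a random walk with some exponential moment whose hitting measure is the Lebesgue measure. Kaimanovich and Le Prince conjectured that finite support forces singularity. We show that the discrete series obstructs regularity of hitting measures, well beyond finite support and beyond rank one. For a rank one symmetric space $X$ of even dimension at least four, an exponential moment of one fixed order $a(X)$ forces singularity on every non-elementary discrete group, with at most finitely many exceptions up to conjugacy. For finitely supported walks there are no exceptions. In arbitrary real rank, if $G$ has discrete series, then there is $k=k(G)$ such that no finitely supported walk on an infinite discrete subgroup of $G$ has a stationary density of class $C^k$.
\end{abstract}

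\maketitle

\section{Introduction}

A random walk on a discrete subgroup $\Gamma$ of a semisimple Lie group $G$ gives rise to a stationary measure $\nu$ on the Furstenberg boundary $G/P$, called its hitting measure. We study how regular $\nu$ can be. Furstenberg \cite{Fur71} found, on every lattice, a walk for which $\nu$ is the Lebesgue measure $\lambda$. On a cocompact lattice, the construction of Lyons and Sullivan \cite{LS84} gives such a walk with an exponential moment of some positive order; see \cite{BP21}. The opposite behaviour is expected when the steps are bounded.

\begin{conjecture}[Kaimanovich and Le Prince \cite{KLP11}]\label{conj}
If $\mu$ is finitely supported and its support generates a Zariski dense discrete subgroup of $G$, then $\nu$ is singular with respect to $\lambda$.
\end{conjecture}

For non-uniform lattices of rank one this goes back to Guivarc'h--Le Jan \cite{GLJ93}; see also \cite{BHM11,GT20,RT21}. Groups of infinite covolume were studied by Kim--Zimmer \cite{KZ25} and Lee--Tiozzo--Van Limbeek \cite{LTvL25}. Bogachev--Kosenko--Tiozzo \cite{BKT25} treated cocompact Fuchsian and Kleinian groups close to a non-uniform lattice. All cocompact Fuchsian groups were then settled by B\'enard \cite{Ben26} and, independently, by Kosenko--Tiozzo \cite{KT26}. Bogachev \cite{Bog26} extended the latter proof to cocompact real hyperbolic lattices with a convex cocompact codimension-one subgroup, which include all cocompact Kleinian groups.

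The last three proofs use finite support in an essential way. In \cite{Ben26} it makes a covariance form rational on the character torus. In \cite{KT26,Bog26} it provides a barrier that no path can jump over. Neither a character torus of positive dimension nor a codimension-one subgroup exists for a lattice with property~(T). This leaves two basic questions. Where, between finite support and a small exponential moment, does absolute continuity become impossible? And is there an obstruction which survives in higher rank?

Our first result places the transition at the exponential scale, with an exponent that does not depend on the group. Let $X$ be one of the spaces
\begin{equation}\label{eq:list}
\HH^{2n}_{\R},\qquad \HH^n_{\CC},\qquad \HH^n_{\mathbf H}\quad (n\ge2),\qquad \HH^2_{\mathbf O}.
\end{equation}
These are the rank one symmetric spaces of noncompact type and even dimension at least four. Fix $o\in X$ and write $|g|=d(o,go)$.

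\begin{theorem}\label{th:moment}
There are constants $a=a(X)$ and $v=v(X)$ with the following property. Let $\mu$ be a probability measure whose support generates a non-elementary discrete subgroup $\Gamma<\mathrm{Isom}(X)^\circ$, and assume that
\begin{equation}\label{eq:moment}
\sum_{g}\mu(g)\,e^{a|g|}<\infty .
\end{equation}
Then the hitting measure of $\mu$ is singular with respect to the Lebesgue measure on $\partial X$, unless $\Gamma$ is a cocompact lattice with $\vol(\Gamma\backslash X)\le v$.
\end{theorem}

By Wang's theorem \cite{Wang72}, the possible exceptions form finitely many conjugacy classes. We do not assume that $\mu$ is symmetric, or that its support generates $\Gamma$ as a semigroup. The walks of Lyons and Sullivan show that \eqref{eq:moment} cannot be replaced by an exponential moment of unspecified order. For bounded steps, the same proof leaves no exceptions.

\begin{theorem}\label{th:finite}
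If the measure $\mu$ in Theorem~\ref{th:moment} is finitely supported, then its hitting measure is singular.
\end{theorem}

We now turn to arbitrary rank. Bourgain \cite{Bou12} and Benoist--Quint \cite{BQ18} constructed, for every $k$, finitely supported walks on \emph{dense} subgroups whose stationary density is of class $C^k$. We prove that discreteness puts a ceiling on this regularity.

\begin{theorem}\label{th:higher}
Let $G$ be a connected semisimple Lie group with finite center and no compact factors, and assume that $G$ has discrete series. Let $P$ be a minimal parabolic subgroup. There is $k=k(G)$ such that, for every finitely supported probability measure $\mu$ whose support generates an infinite discrete subgroup of $G$, no $\mu$-stationary probability measure on $G/P$ has a density of class $C^k$.
\end{theorem}

This applies to all lattices in $\mathrm{Sp}_{2n}(\R)$, in $\mathrm{SU}(p,q)$, in $\mathrm{SO}^\circ(p,q)$ with $pq$ even, and in products of such groups. For $\mathrm{PSL}_2(\R)\times\mathrm{PSL}_2(\R)$ the density cannot even be Lipschitz; see Section~\ref{sec:examples}. Theorem~\ref{th:higher} is weaker than Conjecture~\ref{conj}, which we do not prove in higher rank, and it does not cover $\mathrm{SL}_N(\R)$ for $N\ge3$.

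The main idea is to twist by a finite-dimensional non-unitary representation $F$ of $G$. For suitable $F$, the space of smooth densities tensored with $F$ maps onto a discrete series representation $D$. A smooth stationary density then produces a nonzero $\ell^2$ solution of the twisted harmonic equation on $\Gamma$. For finitely supported $\mu$ this contradicts L\"uck's twisting conjecture, proved for sofic groups by Boschheidgen and Jaikin-Zapirain \cite{BJ}.

In rank one we must start from a density that is merely integrable. We place it in a space $W$ of measures which also contains the smooth densities. An index theorem for the geodesic flow transfers the twisted solutions from the smooth densities to $W$. Returning from the flow to the random walk is possible only if the twist costs at most one derivative, and each space in \eqref{eq:list} has a discrete series that meets this bound. We end up with the inequality $\dim_\Gamma D\le\dim F$, which bounds the covolume.

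Twisted coefficients were used for Conjecture~\ref{conj} in \cite{Ben26}, and von Neumann dimension over a subgroup in \cite{Bog26}. The comparison of the Green function with the distance comes from \cite{BHM11}. Lemma~\ref{lem:sweep} is related to the barriers of \cite{KT26} and to Gou\"ezel's pre-Ancona estimates \cite{Gou14}. Our function spaces follow the anisotropic approach to Anosov flows \cite{Liv04}, and Lemma~\ref{lem:functional} adapts the horocyclic invariance argument of \cite{DFG15}.

\section{Preliminaries}

\subsection{Rank one symmetric spaces}

Let $X$ be as in \eqref{eq:list}, with maximal sectional curvature $-1$, and let $G=\mathrm{Isom}(X)^\circ$. Let $Q$ be the volume entropy of $X$, so that $3\le\dim\partial X\le Q$. Given a discrete group $\Gamma<G$, we choose $o$ with trivial stabilizer and identify $x\in\Gamma$ with $xo$. Constants $C,c>0$ may depend on $\Gamma$, on $\mu$ and on an auxiliary angle $\varepsilon$, but not on group elements or on the scale $n$.

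We give $\partial X$ the round metric $\angle$ and the round probability measure $\lambda$ seen from $o$. Gromov products $(\cdot|\cdot)$ are based at $o$. Let $g^\pm\in\partial X$ be the direction of $g^{\pm1}o$, chosen arbitrarily if $go=o$, and put
$$
B_\varepsilon(g)=\{\xi\in\partial X:\angle(\xi,g^-)\ge\varepsilon\}.
$$
We use three standard facts. The second follows from the Cartan decomposition, since the split torus acts on the open Bruhat cell by the dilations $(y,z)\mapsto(e^{-t}y,e^{-2t}z)$.

\begin{enumerate}
\item[(G1)] We have $\angle(x^+,y^+)\le Ce^{-(x|y)}$. In particular, $\angle(x^+,y^+)\ge\varepsilon$ implies $d(x,y)\ge|x|+|y|-C$. At most $Ce^{Qu}$ elements $y\in\Gamma$ satisfy $(x|y)\ge t$ and $|y|\le t+u$.
\item[(G2)] The map $g$ sends $B_\varepsilon(g)$ within $O(e^{-|g|})$ of $g^+$, and its derivatives of each positive order are $O(e^{-|g|})$ there. Its Jacobian is $J_g(\xi)=e^{-Q|g|+2Q(\xi|g^{-1})}$. On $B_\varepsilon(g)$, the function $\log J_g+Q|g|$ and each of its derivatives are bounded uniformly in $g$.
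\item[(G3)] If $\xi\in gB_\varepsilon(g)$, then the ray $[o,\xi)$ passes within $C$ of $go$. Conversely, if it passes within $R$ of $go$ and $|g|$ is large, then $\xi\in gB_{\varepsilon(R)}(g)$. A ball of radius $r\le1$ for the visual metric $e^{-(\xi|\eta)}$ has measure $\asymp r^Q$, so the Lebesgue differentiation theorem holds for these balls.
\end{enumerate}

\begin{lemma}\label{lem:partition}
Let $\Gamma$ be cocompact. There are $R,\varepsilon_0>0$ such that for all large $n$ there is a smooth partition of unity $(\chi_\gamma)$ on $\partial X$, indexed by $S_n=\{\gamma\in\Gamma:n\le|\gamma|\le n+R\}$, with the following property. The functions $\chi_\gamma\circ\gamma$ are supported in $B_{\varepsilon_0}(\gamma)$ and are bounded in each $C^j$, uniformly in $\gamma$ and $n$.
\end{lemma}

\begin{proof}
Let $\beta_\gamma\ge0$ be a fixed smooth function of $\angle(\cdot,\gamma^-)$, supported in $B_{\varepsilon_0}(\gamma)$ and equal to $1$ on $B_{2\varepsilon_0}(\gamma)$. By cocompactness and (G3), we can choose $R$ and $\varepsilon_0$ so that $\sum_{\gamma\in S_n}\beta_\gamma\circ\gamma^{-1}\ge1$. Let $\chi_\gamma$ be $\beta_\gamma\circ\gamma^{-1}$ divided by this sum. If the supports for $\gamma$ and $\gamma'$ meet, then $\gamma^{-1}\gamma'$ lies in a fixed finite set by (G3). This gives the bounds.
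\end{proof}

We write $H^m=H^m(\partial X)$ for the Sobolev space, and $\|\cdot\|_e$ for the distance from an operator to the compact operators.

\begin{lemma}\label{lem:sobolev}
Let $m\ge Q+1$ be an integer, and let $\chi$ be smooth and supported in $B_\varepsilon(g)$. The operator $S\varphi=\chi\cdot(\varphi\circ g)$ on $H^m$ satisfies
$$
\|S\|\le C\|\chi\|_{C^m},\qquad \|S\|_e\le C\|\chi\|_{C^m}\,e^{-(m-Q/2)|g|}.
$$
\end{lemma}

\begin{proof}
By (G2), the derivatives of $S\varphi$ up to order $m$ are bounded on $B_\varepsilon(g)$ by $C\|\chi\|_{C^m}\sum_{j\le m}e^{-j|g|}|\nabla^j\varphi|\circ g$. The $j$th summand has $L^2$ norm at most $Ce^{(Q/2-j)|g|}\|\nabla^j\varphi\|_2$. For $j<Q/2$ we use instead $\|\nabla^j\varphi\|_\infty\le C\|\varphi\|_{H^m}$. This bounds $\|S\|$. Along a weakly null sequence in $H^m$, the summands with $j<m$ tend to zero. This bounds $\|S\|_e$.
\end{proof}

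\subsection{Random walks}

Let $\supp\mu$ generate a non-elementary discrete group $\Gamma<G$, and let $w_j=g_1\cdots g_j$ be the random walk. It converges almost surely to a point $w_\infty\in\partial X$. The law $\nu$ of $w_\infty$ is non-atomic and is the unique stationary probability measure \cite{Kai00}. The absolutely continuous part of $\nu$ is again stationary, so $\nu$ is either singular or absolutely continuous.

Since $\Gamma$ is non-amenable, the Markov operator $\Mk$ satisfies $\|\Mk^j\|\le Ce^{-cj}$ on $\ell^2(\Gamma)$ \cite{DG73}. Hence the Green function $\Gr(x,y)=\sum_j\mu^{*j}(x^{-1}y)$ is the kernel of a bounded operator. By Cauchy--Schwarz and (G1), there is $c>0$ with
\begin{equation}\label{eq:progress}
\mathbb P(|w_j|\le cj)\le Ce^{-cj}.
\end{equation}
Stopping the walk from $x$ at its first visit to $y$ gives
\begin{equation}\label{eq:domination}
x\nu\ \ge\ \frac{\Gr(x,y)}{\Gr(e,e)}\;y\nu .
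\end{equation}

\subsection{Von Neumann dimension}

A \emph{Hilbert $\Gamma$-module} $\cH$ is a closed subspace of some $\ell^2(\Gamma;\cK)$ that is invariant under left translations. If a bounded equivariant map $\cH_1\to\cH_2$ is injective, then $\dim_\Gamma\cH_1\le\dim_\Gamma\cH_2$. If it has dense range, the reverse inequality holds \cite{Luck02}. Cokernels are taken modulo the closure of the range.

The equivariant operators on $\cH$ form a von Neumann algebra with a semifinite trace. Let $\mathfrak K$ be the closed ideal generated by the projections of finite trace. If an operator on $\cH$ is the restriction of a finite sum $\sum R_\gamma\otimes T_\gamma$, where $R_\gamma$ is right translation, then its distance to $\mathfrak K$ is at most $\sum\|T_\gamma\|_e$. We use the homotopy invariance of Breuer's index \cite{Br68}, \cite[Appendix B]{PR94} in the following form. \emph{If an operator is joined to the identity by a norm continuous path of operators invertible modulo $\mathfrak K$, then its kernel and cokernel have the same finite dimension.}

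\begin{theorem}[{\cite[Theorem 1.1]{BJ}}]\label{th:BJ}
Let $\Gamma$ be sofic and let $\sigma:\Gamma\to\mathrm{GL}_d(\CC)$ be a homomorphism. The substitution $g\mapsto\sigma(g)g$ multiplies the von Neumann rank of every matrix over $\CC[\Gamma]$ by $d$.
\end{theorem}

Let $(\rho,F)$ be a finite-dimensional representation of $\Gamma$. We call $u:\Gamma\to F^*$ \emph{$\rho$-harmonic} if
$$
u(\gamma)=\sum_g\mu(g)\,\rho^*(g)\,u(\gamma g)\qquad\text{for all }\gamma\in\Gamma .
$$
Suppose that $T$ is a linear functional on $Z\otimes F$, where $Z$ is a $\Gamma$-invariant space of measures containing a stationary measure $\nu$. Then
\begin{equation}\label{eq:poisson}
u_T(\gamma)(v)=T\big(\gamma\nu\otimes\rho(\gamma)v\big)
\end{equation}
is $\rho$-harmonic, provided that $T$ may be applied term by term to the translates of $\nu=\sum\mu(g)g\nu$.

\begin{lemma}\label{lem:vanish}
If $\mu$ is finitely supported and its support generates an infinite linear group $\Gamma$, then every $\rho$-harmonic function in $\ell^2(\Gamma;F^*)$ is zero.
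\end{lemma}

\begin{proof}
The operator $I-\Mk$ is injective on $\ell^2(\Gamma)$ by the maximum principle, because $\supp\mu$ generates an infinite semigroup. So $1-\sum\mu(g)g$ has rank one. The group $\Gamma$ is finitely generated and linear, hence residually finite, hence sofic. By Theorem~\ref{th:BJ}, the operator $I-\sum\mu(g)\,\rho^*(g)\otimes R_g$ has full rank, so it is injective.
\end{proof}

\section{Auxiliary results}

\subsection{Discrete series as quotients of twisted densities}

In this subsection $G$ is a connected semisimple group with trivial center, no compact factors and discrete series. Let $K$ be a maximal compact subgroup and $P=MAN$ a minimal parabolic subgroup. Let $\Dens$ be the space of smooth complex densities on $G/P$. We write $\Ind$ for unnormalized induction from $P$, so that $\Ind(\CC)=C^\infty(G/P)$ and $\Ind(E\otimes F)=\Ind(E)\otimes F$ for every finite-dimensional $G$-module $F$. Let $\delta$ be the half-sum of a system of positive roots of $\fg_\CC$ containing the roots of $\fn$.

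\begin{proposition}\label{prop:general}
There are a finite-dimensional representation $(\rho,F)$ of $G$, a discrete series representation $D$ with trivial infinitesimal character, and a nonzero continuous $G$-map $\Psi:\Dens\otimes F\to D^\infty$.
\end{proposition}

\begin{proof}
Let $D_0$ be the Harish-Chandra module of a discrete series representation with trivial infinitesimal character. It suffices to embed $D_0$ in $\Ind(\CC)\otimes F^*$ for some $F$. Indeed, the transposed map is then continuous on smooth vectors by the Casselman--Wallach theorem \cite[Chapter 11]{Wal92}. Call an $MA$-module \emph{rational} if it extends holomorphically to the complex Levi subgroup.

\emph{Step 1: $D_0$ embeds in $\Ind(E)$ for some rational irreducible $E$.} The space $\Ext^i_{\fg,K}(D_0,\CC)$ is nonzero for exactly one value of $i$ \cite[II.5]{BW00}. The cohomology of the de Rham complex of $G/P$ is a nonzero sum of trivial modules. The hypercohomology spectral sequence with $E_2$-term $\Ext^i_{\fg,K}(D_0,H^j(G/P))$ therefore degenerates and has nonzero limit. The terms of the de Rham complex are filtered by modules $\Ind(E)$ with $E$ rational and irreducible. So $\Ext^*_{\fg,K}(D_0,\Ind(E))\ne0$ for one such $E$.

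By Shapiro's lemma and the Hochschild--Serre spectral sequence, $E$ is a constituent of some $H_i(\fn,D_0)$. Homology is unchanged by $\fn$-adic completion \cite{Cas78}, \cite[\S2]{HS83}, so $H_i(\fn,D_0)$ injects into $H_i(\fn,D_0/\fn^jD_0)$ for large $j$. The constituents of the latter occur in tensor products of $D_0/\fn D_0$ with rational modules. Hence $D_0/\fn D_0$ has a rational constituent, and therefore a rational irreducible quotient. Frobenius reciprocity gives the embedding.

\emph{Step 2: each such $\Ind(E)$ embeds in $\Ind(\CC)\otimes F^*$ for some $F$.} Put $\chi=\det(\mathrm{Ad}|_{\fn})$. For $l\ge1$, the character $\chi^l$ is the highest weight line of a finite-dimensional $G$-module $F_1$. Thus $\Ind(E)\subset\Ind(E\otimes\chi^{-l})\otimes F_1$. For large $l$, the lowest weight $\omega$ of $E\otimes\chi^{-l}$ is antidominant, so $E\otimes\chi^{-l}=F_2/\fn F_2$ for an irreducible $G$-module $F_2$. Then $\Ind(E\otimes\chi^{-l})$ is a quotient of $\Ind(\CC)\otimes F_2$, and its infinitesimal character is $\omega-\delta$. The other pieces of the natural filtration have infinitesimal characters $\omega'-\delta$, where $\omega'\ne\omega$ is a weight of $F_2$. Since $|\omega'-\delta|<|\omega-\delta|$, this quotient is a direct summand. Take $F^*=F_2\otimes F_1$.
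\end{proof}

In rank one we need the smallest possible twist.

\begin{proposition}\label{prop:rankone}
For $X$ as in \eqref{eq:list}, one can choose $F$ in Proposition~\ref{prop:general} so that $\|\rho(g)\|\le e^{\kappa|g|}$ with $\kappa\le Q/2+1$.
\end{proposition}

\begin{proof}
Let $H$ be the positive unit vector in the Lie algebra of $A$. Let $\beta$ be the positive real root of a Cartan subalgebra containing $H$, and let $s$ be the reflection in $\beta$. Take $F^*$ irreducible with the highest weight $\Lambda$ given below, in the usual coordinates, and put $\kappa=\Lambda(H)$.
\begin{center}\footnotesize
\begin{tabular}{cccccc}
\toprule
$X$ & $Q$ & $H$ & $\Lambda$ & $\Lambda+s\delta$ & $\kappa$\\
\midrule
$\HH^{2n}_\R$ & $2n-1$ & $(1,0,\dots,0)$ & $(n,1,\dots,1)$ & $(\frac12,n-\frac12,\dots,\frac32)$ & $n$\\[2pt]
$\HH^n_\CC$ & $2n$ & $(1,0,\dots,0,-1)$ & $(n,-1,\dots,-1)$ & $(\frac n2,\frac n2-2,\dots,-\frac n2,\frac n2-1)$ & $n+1$\\[2pt]
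$\HH^n_{\mathbf H}$ & $4n+2$ & $(1,1,0,\dots,0)$ & $(2n+1,1,0,\dots,0)$ & $(n+1,-n,n-1,\dots,1)$ & $2n+2$\\[2pt]
$\HH^2_{\mathbf O}$ & $22$ & $(2,0,0,0)$ & $(6,3,1,1)$ & $\frac12(1,11,5,3)$ & $12$\\
\bottomrule
\end{tabular}
\end{center}
In each case $\Lambda$ is dominant and lies in the root lattice. The norm bound follows from the Cartan decomposition. Moreover, $\lambda'=\Lambda+s\delta$ is conjugate to $\delta$ under the Weyl group, and $\langle\lambda',\beta^\vee\rangle=1$. So $\beta$ is a simple root of the positive system defined by $\lambda'$.

The submodule $\Ind((F^*)^{\fn})$ of $\Ind(\CC)\otimes F^*$ is the principal series with parameter $\lambda'$. This means that its $M$-type has infinitesimal character $\lambda'|_{H^\perp}$, and that its normalized $A$-parameter is $\lambda'(H)=\kappa-Q/2>0$. As $M$ is connected, these data determine it.

We now apply the rank one case of the theorem of Knapp and Wallach \cite{KW76}; see also \cite{BS80} and \cite[Chapters 5--6]{Col85}. It says that a principal series with regular integral parameter $\lambda'$, for which the real root $\beta$ is positive and simple, contains a discrete series submodule. The Harish-Chandra parameter of this submodule is the Cayley transform of $\lambda'$. We transpose as before.
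\end{proof}

\subsubsection*{Choice of constants} For the rest of this section $X$ is as in \eqref{eq:list}, and $F,D,\Psi,\kappa$ are those of Proposition~\ref{prop:rankone}. Let $D^{(q)}$ be the Sobolev space of $D$ of order $q=\dim G$. By continuity, $\Psi$ is bounded from $H^{m_0}\lambda\otimes F$ to $D^{(q)}$ for some integer $m_0$. We put
$$
m=\max(m_0+Q,\ 2Q+2),\qquad a=4m .
$$
These numbers depend only on $X$, and $\Psi:H^m\lambda\otimes F\to D^{(q)}$ is Hilbert--Schmidt.

\subsection{Consequences of absolute continuity}

Until the end of this section, $\mu$ is as in Theorem~\ref{th:moment} and \emph{we assume that $\nu=f\lambda$ with $f\in L^1(\lambda)$}.

\begin{lemma}\label{lem:green}
We have $\Gr(x,y)\le Ce^{-Qd(x,y)}$. Moreover, there are $z_n\in\Gamma$ with $z_n^+\to\zeta\in\partial X$, and a smooth positive function $\psi$ on $\partial X\setminus\{\zeta\}$, such that $e^{Q|z_n|}z_n\nu\to\psi\lambda$ in total variation on compact subsets of $\partial X\setminus\{\zeta\}$.
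\end{lemma}

\begin{proof}
Choose $R$ such that $\mathbb P(|w_j|>Rj)\le1/8$ for all $j$. Call $y$ \emph{bad} if $\Gr(e,y)<c_0e^{-Q|y|}$. By (G1), the expected number of visits to bad points with $|y|\le Rn$ is at most $Cc_0n$. So, if $c_0$ is small, then $\mathbb P(w_j\text{ is bad})\le1/4$ for infinitely many $j$.

The point $w_j^{-1}w_\infty$ has the non-atomic law $\nu$ and is independent of $w_j$. For small $\varepsilon$ it therefore lies in $B_\varepsilon(w_j)$ with probability at least $3/4$. With probability at least $1/2$, it happens infinitely often that $w_j$ is not bad and $w_\infty\in w_jB_\varepsilon(w_j)$. We obtain a Lebesgue point $\xi_0$ of $f$ with $f(\xi_0)>0$, and a sequence $y_n\to\infty$ in $\Gamma$, such that
$$
\xi_0\in y_nB_\varepsilon(y_n),\qquad \Gr(e,y_n)\ge c_0e^{-Q|y_n|}.
$$

Put $z_n=y_n^{-1}$, and pass to a subsequence with $z_n^+\to\zeta$. The density of $z_n\nu$ is $(f\circ y_n)J_{y_n}$. By (G2), (G3) and Lebesgue differentiation, $f\circ y_n\to f(\xi_0)$ in $L^1$ on compact subsets of $\partial X\setminus\{\zeta\}$. This gives the convergence, with $\psi=f(\xi_0)e^{2Q(\cdot|\zeta)}$.

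By \eqref{eq:domination}, $e^{Q|z_n|}z_n\nu\ge c\nu$. Hence $f$ is locally essentially bounded away from $\zeta$. The set of points where it is not locally essentially bounded is mapped into itself by each $g\in\supp\mu$, since $\nu\ge\mu(g)g\nu$. As $\Gamma$ does not fix $\zeta$, this set is empty, and $f\in L^\infty$. Finally, choose $\varepsilon$ such that $\nu(B_\varepsilon(y))\ge1/2$ for all $y$. Then \eqref{eq:domination} gives $\Gr(e,y)\le C\nu(yB_\varepsilon(y))\le Ce^{-Q|y|}$.
\end{proof}

The next lemma replaces a distant source by sources near the origin.

\begin{lemma}\label{lem:sweep}
For every $\varepsilon>0$ and $z\in\Gamma$ there are numbers $0\le b_z(x)\le Ce^{-Q|z|-2m|x|}$ such that
$$
z\nu=\sum_{x\in\Gamma}b_z(x)\,x\nu\qquad\text{on }\{\xi:\angle(\xi,z^+)\ge\varepsilon\}.
$$
\end{lemma}

\begin{proof}
Put $\theta(x)=\angle(x^+,z^+)$ and $r_n=\varepsilon/2-\varepsilon/(4n)$. Define
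$$
\Sigma=\{x\in\Gamma:\ |x|\le n\text{ and }\theta(x)\ge r_n\text{ for some }n\ge1\}.
$$
Let $b_z(x)$ be the probability that the walk from $z$ first enters $\Sigma$ at $x$. Every path converging to a point $\xi$ with $\angle(\xi,z^+)\ge\varepsilon$ enters $\Sigma$, so the identity follows from the strong Markov property. For $|x|<2$ the bound follows from $b_z(x)\le\Gr(z,x)$.

Let $n+1\le|x|<n+2$ with $n\ge1$, and consider a path that first enters $\Sigma$ at $x$. Then $\theta(x)\ge r_{n+1}$. Let $y$ be the last earlier position with $\theta(y)<r_n$. All subsequent positions up to $x$ have $\theta\ge r_n$ and lie at distance more than $n$ from $o$.

If $\theta(y)<\varepsilon/8$, then the next jump has length at least $|y|+n-C$ by (G1). By Lemma~\ref{lem:green} and \eqref{eq:moment}, these paths contribute at most
$$
C\sum_ye^{-Q|z|+Q|y|}\,e^{-a(|y|+n)}\le Ce^{-Q|z|-an}.
$$

Suppose that $\theta(y)\ge\varepsilon/8$. On such points $\Gr(z,y)\le Ce^{-Q|z|-Q|y|}$, a function of $y$ with $\ell^2$ norm at most $Ce^{-Q|z|}$. Between $y$ and $x$, the angle $\theta$ increases by at least $c/n^2$, whereas a jump of length at most $n/2$ changes it by at most $Ce^{-n/2}$. So this part of the path either has at least $L=ce^{n/2}/n^2$ steps, or contains a jump longer than $n/2$. Let $\Mk'$ be the part of $\Mk$ made of such jumps, so that $\|\Mk'\|\le Ce^{-an/2}$. These paths contribute at most
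$$
Ce^{-Q|z|}\Big(\sum_{j\ge L}\|\Mk^j\|+\|\Gr\,\Mk'\,\Gr\|\Big)\le Ce^{-Q|z|-an/2}.
$$
Since $a=4m$, the bound follows.
\end{proof}

\begin{lemma}\label{lem:lambda}
There are smooth functions $\varphi_x$ with $\|\varphi_x\|_{C^m}\le Ce^{-2m|x|}$ such that $\lambda=\sum_{x\in\Gamma}\varphi_x\cdot x\nu$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:sweep} to the points $z_n$ of Lemma~\ref{lem:green}, multiply by $e^{Q|z_n|}$, and pass to a subsequential limit. We get $\psi\lambda=\sum b(x)\,x\nu$ on $O=\{\xi:\angle(\xi,\zeta)>\varepsilon\}$, with $0\le b(x)\le Ce^{-2m|x|}$. Translating by an element $\gamma$ with $\gamma\zeta\ne\zeta$ gives a similar identity on $\gamma O$. For small $\varepsilon$, the sets $O$ and $\gamma O$ cover $\partial X$. Divide each identity by its smooth positive density, and add them using a partition of unity.
\end{proof}

\begin{lemma}\label{lem:cocompact}
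The group $\Gamma$ is cocompact.
\end{lemma}

\begin{proof}
Otherwise the Dirichlet domain centered at $o$ contains a ray from $o$. Let $p_n$ be the point of this ray at distance $2n$ from $o$, so that $d(p_n,\Gamma o)=2n$. Let $O_n$ be the shadow from $o$ of the unit ball about $p_n$. Then $\lambda(O_n)\ge ce^{-2Qn}$.

Put $J=n^2$. By \eqref{eq:moment} and \eqref{eq:progress}, the following holds outside an event of probability at most $Cn^2e^{-an}$: the first $J$ jumps have length at most $n$, and $|w_j|\ge cj$ and $|g_{j+1}|\le cj/2$ for all $j\ge J$. Assume this, and let $|x|\le n$. By (G1), the angle between $(xw_J)^+$ and $xw_\infty$ is at most $Ce^{n-cn^2/2}$.

If $xw_\infty\in O_n$ and $n$ is large, it follows that the segment $[x,xw_J]$ passes within $C$ of $p_n$. But its endpoints are joined by a broken geodesic of length at most $n^3$ which stays at distance at least $n$ from $p_n$. This is impossible in a Gromov hyperbolic space for large $n$ \cite[III.H.1.6]{BH99}. Hence $x\nu(O_n)\le Cn^2e^{-an}$ whenever $|x|\le n$. Lemma~\ref{lem:lambda} now gives $\lambda(O_n)\le Ce^{(Q-2m)n}$. This is a contradiction, because $2m>3Q$.
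\end{proof}

\subsection{Two spaces of measures}

Let $V=H^m\lambda$. Let $W$ be the space of measures of the form
$$
w=\sum_{y\in\Gamma}\varphi_y\cdot y\nu,\qquad \sum_ye^{2m|y|}\|\varphi_y\|_{H^m}^2<\infty ,
$$
with the quotient Hilbert norm. These series converge in total variation. The group $\Gamma$ acts on $V$ and $W$ by bounded operators, and both spaces are modules over the algebra $H^m$. By Lemma~\ref{lem:lambda}, \emph{$V$ is continuously included in $W$}. By Lemma~\ref{lem:sweep},
\begin{equation}\label{eq:far}
\|\chi\cdot z\nu\|_W\le C\|\chi\|_{H^m}\,e^{-Q|z|}\qquad\text{if }\angle(z^+,\supp\chi)\ge\varepsilon .
\end{equation}

\begin{lemma}\label{lem:zoom}
Let $g\in\Gamma$, and let $\chi$ be smooth and supported in $B_\varepsilon(g)$. On both $V$ and $W$, the operator $Aw=\chi\cdot g^{-1}w$ satisfies
$$
\|A\|\le C\|\chi\|_{C^m}\,e^{-Q|g|},\qquad \|A\|_e\le C\|\chi\|_{C^m}\,e^{-(m-Q/2)|g|}.
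$$
\end{lemma}

\begin{proof}
Let $S$ be as in Lemma~\ref{lem:sobolev}. On $V$ we have $A(\varphi\lambda)=J_g\,(S\varphi)\lambda$, and the claim follows from that lemma and (G2).

On $W$ we have $Aw=\sum_y(S\varphi_y)\cdot z\nu$, where $z=g^{-1}y$. It suffices to estimate this as an operator from coefficient sequences to $W$. If $\angle(z^+,g^-)>\varepsilon/2$, then $|y|\ge|g|+|z|-C$ by (G1). These terms together define an operator of norm at most $C\|S\|e^{-m|g|}$.

For each remaining $y$, Lemma~\ref{lem:sweep} shows that $z\nu$ agrees on $B_\varepsilon(g)$ with an element $w_y\in W$ of norm at most $Ce^{-Q|z|}\le Ce^{-Q|g|+Q|y|}$. The corresponding term is the operator $(\varphi_x)_x\mapsto(S\varphi_y)\,w_y$. Its norm is at most $Ce^{-Q|g|}e^{(Q-m)|y|}\|S\|$, and the same bound holds for essential norms, with $\|S\|_e$ in place of $\|S\|$. These bounds are summable in $y$, since $m>2Q$.
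\end{proof}

\subsection{The index of the geodesic flow}

In Hopf coordinates, the unit tangent bundle of $X$ is
$$
Y=\{(\eta,t,\xi)\in\partial X\times\R\times\partial X:\ \eta\ne\xi\}.
$$
Here $\eta$ and $\xi$ are the backward and forward endpoints, and $t$ is the value of the Busemann function of $\eta$. The geodesic flow translates $t$. The group acts on $\xi$ in the usual way, and on the first two coordinates by $\gamma(\eta,t)=(\gamma\eta,\,t+Q^{-1}\log J_\gamma(\eta))$. By Lemma~\ref{lem:cocompact}, there is a real function $\vartheta\in C_c^\infty(Y)$ with $\sum_\gamma(\vartheta\circ\gamma^{-1})^2=1$.

Let $Z$ be $V$ or $W$. Let $E_Z=(Z\otimes F)^*$, with the dual actions of $\Gamma$ and of $C^\infty(\partial X)$. Put $\cK_Z=H^m(\partial X\times\R;E_Z)$. The group $\Gamma$, the flow and the functions $\omega\in C_c^\infty(Y)$ act on $\cK_Z$ by bounded operators:
\begin{gather*}
(\gamma U)(\eta,t)=\gamma\cdot U(\gamma^{-1}(\eta,t)),\qquad (\Phi_sU)(\eta,t)=U(\eta,t+s),\\
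(\omega U)(\eta,t)=\omega(\eta,t,\cdot)\,U(\eta,t).
\end{gather*}
For $U\in C_c^\infty(Y)\cdot\cK_Z$, put $U^\gamma=\vartheta\cdot\gamma^{-1}U$. Only finitely many $U^\gamma$ are nonzero, and $U=\sum_\gamma\gamma(\vartheta U^\gamma)$. Let $\cH_Z$ be the completion of this space for the norm
$$
\|U\|^2=\sum_{\gamma\in\Gamma}\|U^\gamma\|_{\cK_Z}^2 .
$$
It is a Hilbert $\Gamma$-module inside $\ell^2(\Gamma;\cK_Z)$. Each $\omega\in C_c^\infty(Y)$ meets the supports of only finitely many translates of $\vartheta$. Hence $\omega U\in\cK_Z$ is defined for all $U\in\cH_Z$, and
\begin{equation}\label{eq:local}
\sum_\gamma\|\omega\cdot\gamma^{-1}U\|^2_{\cK_Z}\le C_\omega\|U\|^2 .
\end{equation}
The flow is given by
\begin{equation}\label{eq:matrix}
(\Phi_sU)^x=\sum_\gamma\Phi_{s,\gamma}\,U^{x\gamma},\qquad \Phi_{s,\gamma}U'=\vartheta\cdot\Phi_s\gamma(\vartheta U').
\end{equation}
The sum is finite for bounded $s$. Thus $\Phi_s$ is a strongly continuous group of equivariant operators on $\cH_Z$. Let $\cX_Z$ be its generator.

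\begin{proposition}\label{prop:index}
We have $\dim_\Gamma\ker\cX_Z=\dim_\Gamma\coker\cX_Z<\infty$.
\end{proposition}

\begin{proof}
Fix $z_0>0$ in the resolvent set of $\cX=\cX_Z$, and a smooth probability density $p$ supported in $[0,1]$. For $z\in[0,z_0]$ and $T>0$, put
$$
\mathcal L_{T,z}=\int p(s-T)\,e^{-zs}\,\Phi_s\,ds .
$$
We claim that the distance from $\mathcal L_{T,z}$ to $\mathfrak K$ tends to $0$ as $T\to\infty$, uniformly in $z$.

Consider the term of $\mathcal L_{T,z}$ indexed by $\gamma$ in \eqref{eq:matrix}. If it is nonzero, then some geodesic passes near $o$, and near $\gamma o$ about time $T$ later. So $|\gamma|=T+O(1)$, and there are $O(e^{QT})$ such terms. After a change of variable, the term sends $U'$ to the function
$$
(\eta,t)\longmapsto\gamma\int\Omega(\eta,t,u,\cdot)\,U'(\gamma^{-1}\eta,u)\,du .
$$
Here, with $s=u-t-Q^{-1}\log J_{\gamma^{-1}}(\eta)$,
$$
\Omega(\eta,t,u,\xi)=p(s-T)\,e^{-zs}\,\vartheta(\eta,t,\gamma\xi)\,\vartheta(\gamma^{-1}\eta,u,\xi).
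$$
For large $T$, the support of $\Omega$ has $t$ and $u$ bounded, $\eta\in B_{2\varepsilon}(\gamma^{-1})$ and $\xi\in B_{2\varepsilon}(\gamma)$, where $\varepsilon$ depends only on $\vartheta$. By (G2), each derivative of $\Omega$ is bounded uniformly in $T$, $\gamma$ and $z$.

Expand $\Omega$ in spherical harmonics and Fourier series, and multiply by cutoff functions. This writes $\Omega$ as a sum of products $\chi_1(\eta)q_1(t)q_2(u)\chi_2(\xi)$, with $\chi_1$ supported in $B_\varepsilon(\gamma^{-1})$, $\chi_2$ supported in $B_\varepsilon(\gamma)$, and $q_1,q_2$ supported in a fixed interval. The products of the four $C^m$ norms have uniformly bounded sum.

For one such product, the operator is the composition of three maps: integration against $q_2$, the map $S\otimes A^{t}\otimes\rho^*(\gamma)$ on $H^m\otimes Z^*\otimes F^*$, and multiplication by $q_1$. Here $S\varphi=\chi_1\cdot(\varphi\circ\gamma^{-1})$, and $A^t$ is the transpose of $Aw=\chi_2\cdot\gamma^{-1}w$. We have
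$$
\|S\otimes A^t\|_e\le C\big(\|S\|_e\|A\|+\|S\|\,\|A\|_e\big).
$$
By Lemmas~\ref{lem:sobolev} and \ref{lem:zoom}, the term indexed by $\gamma$ therefore has essential norm at most $Ce^{(\kappa+Q/2-m)T}$. The sum over $\gamma$ is at most $Ce^{(2Q+1-m)T}$, which proves the claim.

Fix $T$ so large that $I-\mathcal L_{T,z}$ is invertible modulo $\mathfrak K$ for all $z\in[0,z_0]$. Put
$$
\mathcal P_z=\int_0^\infty\Big(\int_s^\infty p(u-T)\,du\Big)e^{-zs}\,\Phi_s\,ds .
$$
Integration by parts gives $(z-\cX)\mathcal P_z=I-\mathcal L_{T,z}$. Hence the bounded operators
$$
\mathcal T_z=(z-\cX)(z_0-\cX)^{-1}\qquad\text{and}\qquad(z_0-\cX)\mathcal P_z
$$
commute, and their product is $I-\mathcal L_{T,z}$. So $\mathcal T_z$ is invertible modulo $\mathfrak K$. It is norm continuous in $z$, and $\mathcal T_{z_0}=I$. Therefore $\mathcal T_0$ has index zero. Its kernel and range are those of $\cX$.
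\end{proof}

\begin{lemma}\label{lem:lower}
We have $\dim_\Gamma\ker\cX_W\ge\dim_\Gamma D$.
\end{lemma}

\begin{proof}
The Sobolev inequality on $G$ and the Schur orthogonality relations give
$$
\sum_{\gamma\in\Gamma}|\langle\gamma x,y\rangle|^2\le C\|x\|^2_{D^{(q)}}\|y\|^2\qquad(x\in D^{(q)},\ y\in D).
$$
Define $T_y\in E_V$ by $T_y(w)=\langle\Psi w,y\rangle$. Since $\Psi$ is Hilbert--Schmidt, we get $\sum_\gamma\|\gamma^{-1}T_y\|^2\le C\|y\|^2$. So the constant function $T_y$ defines a flow-invariant element of $\cH_V$. It is the limit of the elements $\sum_{|\gamma|\le n}(\vartheta\circ\gamma^{-1})^2\,T_y$. As $D$ is irreducible, $\Psi$ has dense range, and $y\mapsto T_y$ is injective. This map is equivariant and conjugate-linear. Hence $\dim_\Gamma\ker\cX_V\ge\dim_\Gamma D$.

The inclusion $V\subset W$ gives a restriction map $E_W\to E_V$ with dense range. It induces a bounded equivariant map $\cH_W\to\cH_V$ which has dense range and commutes with the flow. So the induced map $\coker\cX_W\to\coker\cX_V$ has dense range. Applying Proposition~\ref{prop:index} twice, we obtain
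$$
\dim_\Gamma\ker\cX_W=\dim_\Gamma\coker\cX_W\ge\dim_\Gamma\coker\cX_V=\dim_\Gamma\ker\cX_V .
$$
This proves the lemma.
\end{proof}

\subsection{From the flow back to the random walk}

The next two lemmas use the full strength of $\kappa\le Q/2+1$. Since $\#S_n\le Ce^{Qn}$, every $\alpha\in\ell^2(\Gamma)$ satisfies
\begin{equation}\label{eq:critical}
e^{(\kappa-Q-1)n}\sum_{\gamma\in S_n}|\alpha(\gamma)|\le C\,\|\alpha\|_{\ell^2(S_n)}\xrightarrow{\,n\to\infty\,}0 .
\end{equation}

\begin{lemma}\label{lem:functional}
There is an injective equivariant linear map $U\mapsto T$ from $\ker\cX_W$ to $E_W$ such that $\sum_\gamma\|\gamma^{-1}T\|^2\le C\|U\|^2$.
\end{lemma}

\begin{proof}
Let $w\in W\otimes F$ and $\eta\notin\supp w$. Put $U_\eta(w)=(\omega U)(\eta,t)(w)$, where $\omega\in C_c^\infty(Y)$ equals $1$ near $\{(\eta,t)\}\times\supp w$. This does not depend on $\omega$. It does not depend on $t$, because $U$ is flow-invariant. By \eqref{eq:local} and the Sobolev embedding, it is $C^1$ in $\eta$, and for each $\varepsilon>0$ there is $\alpha\in\ell^2(\Gamma)$ with $\|\alpha\|\le C\|U\|$ such that
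\begin{equation}\label{eq:C1}
|(\gamma^{-1}U)_\eta(w)|+|\nabla_\eta(\gamma^{-1}U)_\eta(w)|\le\alpha(\gamma)\|w\|\qquad\text{if }\angle(\eta,\supp w)\ge\varepsilon .
\end{equation}

We claim that $\nabla_\eta U_\eta(w)=0$. By Lemma~\ref{lem:partition} and equivariance,
$$
U_\eta(w)=\sum_{\gamma\in S_n}(\gamma^{-1}U)_{\gamma^{-1}\eta}\big((\chi_\gamma\circ\gamma)\cdot\gamma^{-1}w\big).
$$
Consider a term with $\chi_\gamma w\ne0$. Then $\gamma^+$ is within $O(e^{-n})$ of $\supp w$, so for large $n$ it is at a definite angle from $\eta$. By (G2), the map $\gamma^{-1}$ has derivative $O(e^{-n})$ at $\eta$, and $\gamma^{-1}\eta$ is within $O(e^{-n})$ of $\gamma^-$. So \eqref{eq:C1} applies with $\varepsilon=\varepsilon_0/2$. By Lemma~\ref{lem:zoom}, the argument $(\chi_\gamma\circ\gamma)\cdot\gamma^{-1}w$ has norm $O(e^{(\kappa-Q)n})$. Hence $|\nabla_\eta U_\eta(w)|$ is bounded by a constant, independent of $n$, times the left side of \eqref{eq:critical}. The claim follows.

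The complement of a small closed ball in $\partial X$ is connected. Cutting $w$ into pieces of small support, we conclude that $U_\eta(w)$ takes the same value for all $\eta\notin\supp w$. Fix $\eta_1\ne\eta_2$, and a smooth function $\chi$ equal to $0$ near $\eta_1$ and to $1$ near $\eta_2$. Put
$$
T(w)=U_{\eta_1}(\chi w)+U_{\eta_2}((1-\chi)w).
$$
Then $T(w)=U_\eta(w)$ whenever $\eta\notin\supp w$. So $T$ is independent of the choices, depends equivariantly on $U$, and determines $U$. The estimate follows from \eqref{eq:C1}.
\end{proof}

\begin{lemma}\label{lem:injective}
Let $T\in E_W$ satisfy $\sum_\gamma\|\gamma^{-1}T\|^2<\infty$. If $T(y\nu\otimes v)=0$ for all $y\in\Gamma$ and $v\in F$, then $T=0$.
\end{lemma}

\begin{proof}
The hypotheses are invariant under translation of $T$, and the elements $y(\varphi\nu\otimes v)$ with $\varphi$ smooth span a dense subspace of $W\otimes F$. So it suffices to show that $T(\varphi\nu\otimes v)=0$.

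Let $\pi_n$ be the law of the first position of the walk with $|w_j|\ge n$. If $|y|=n+i$ with $i\ge0$, then Lemma~\ref{lem:green} and \eqref{eq:moment} give
$$
\pi_n(y)\le\sum_{|g|\ge i}\Gr(e,yg^{-1})\,\mu(g)\le Ce^{-Qn-ai}.
$$
In particular, the series $\nu=\sum\pi_n(y)\,y\nu$ converges in $W$. By hypothesis, we may subtract the constant $\varphi(y^+)$ from $\varphi$ in the term indexed by $y$. Inserting the partition of unity, we get
$$
T(\varphi\nu\otimes v)=\sum_{\gamma\in S_n}(\gamma^{-1}T)\big(w_\gamma\otimes\rho(\gamma)^{-1}v\big),
$$
where
$$
w_\gamma=\sum_y\pi_n(y)\,(\chi_\gamma\circ\gamma)\,\big(\varphi\circ\gamma-\varphi(y^+)\big)\cdot\gamma^{-1}y\nu .
$$

Fix $\gamma$. For each $y$ put $i=|y|-n$, $j=|\gamma|-(\gamma|y)$ and $z=\gamma^{-1}y$. Then $|z|=2j+i+O(1)$ and $(z|\gamma^{-1})=j$. By (G1) and (G2), the function multiplying $z\nu$ has $C^m$ norm at most $Ce^{j-n}$.

If $j$ exceeds a fixed constant, then $\angle(z^+,\gamma^-)\le\varepsilon_0/2$ and \eqref{eq:far} applies. For bounded $j$ we use $\|z\nu\|_W\le Ce^{m|z|}$. In both cases the term indexed by $y$ has norm at most $C\pi_n(y)\,e^{j-n}e^{-2Qj+mi}$. By (G1), at most $Ce^{Q(i+j)}$ elements $y$ have given integer parts of $i$ and $j$. Therefore
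$$
\|w_\gamma\|_W\le Ce^{-(Q+1)n}\sum_{i,j\ge0}e^{(1-Q)j}\,e^{(Q+m-a)i}\le Ce^{-(Q+1)n}.
$$
Since $\|\rho(\gamma)^{-1}\|\le Ce^{\kappa n}$, the conclusion follows from \eqref{eq:critical} with $\alpha(\gamma)=\|\gamma^{-1}T\|$.
\end{proof}

\section{Proof of main theorems}

\subsection{Rank one and proof of Theorems~\ref{th:moment} and \ref{th:finite}}

Suppose that $\nu$ is not singular. Then it is absolutely continuous, and $\Gamma$ is cocompact by Lemma~\ref{lem:cocompact}.

Given $U\in\ker\cX_W$, let $T$ be the functional of Lemma~\ref{lem:functional}, and define $u_T$ by \eqref{eq:poisson}. The series $\nu=\sum\mu(g)g\nu$ converges in $W$ by \eqref{eq:moment}, so $u_T$ is $\rho$-harmonic. Since $u_T(\gamma)(v)=(\gamma^{-1}T)(\nu\otimes v)$, the map $U\mapsto u_T$ is bounded and equivariant from $\ker\cX_W$ to $\ell^2(\Gamma;F^*)$. It is injective by Lemmas~\ref{lem:functional} and \ref{lem:injective}. Together with Lemma~\ref{lem:lower}, this gives
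\begin{equation}\label{eq:main}
\dim_\Gamma D\ \le\ \dim_\Gamma\{u\in\ell^2(\Gamma;F^*):u\text{ is $\rho$-harmonic}\}\ \le\ \dim F .
\end{equation}

The dimension $\dim_\Gamma D$ is the covolume of $\Gamma$ times the formal degree of $D$. As $D$ has trivial infinitesimal character, it equals $\vol(\Gamma\backslash X)/\vol(X^c)$, where $X^c$ is the compact dual of $X$ \cite[\S3]{AS77}. Theorem~\ref{th:moment} follows, with
$$
v(X)=\dim F\cdot\vol(X^c).
$$
If $\mu$ is finitely supported, then the middle term of \eqref{eq:main} is zero by Lemma~\ref{lem:vanish}, while $\dim_\Gamma D>0$. This contradiction proves Theorem~\ref{th:finite}. \qed

\subsection{Arbitrary rank and proof of Theorem~\ref{th:higher}}

The center of $G$ is finite and acts trivially on $G/P$, so we may assume that it is trivial. Let $F$, $D$ and $\Psi$ be as in Proposition~\ref{prop:general}. By continuity, there is $k=k(G)$ such that $\Psi$ extends to a bounded map from $C^k(G/P)\lambda\otimes F$ to $D$. Here $\lambda$ is the $K$-invariant probability measure.

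Let $\Gamma$ be the group generated by $\supp\mu$, and suppose that $\nu$ is a stationary probability measure with a $C^k$ density. Let $\pi:D\to\ell^2(\Gamma)$ be a bounded $\Gamma$-map, and put $T(w)=(\pi\Psi w)(e)$. The function \eqref{eq:poisson} is $\rho$-harmonic, and it is given by
$$
u_T(\gamma)(v)=\big(\pi\Psi(\nu\otimes v)\big)(\gamma^{-1}).
$$
It is therefore square summable, and it vanishes by Lemma~\ref{lem:vanish}. Since $D\subset L^2(G)$ and $\Gamma$ is discrete, the maps $\pi$ separate the points of $D$. Hence $\Psi(\nu\otimes F)=0$.

The set of $C^k$ densities $w$ with $\Psi(w\otimes F)=0$ is a closed $G$-invariant subspace. It contains $\nu$, so it contains the average of $\nu$ over $K$, which is $\lambda$. By Kostant's theorem \cite{Kos69}, the translates of $\lambda$ span a dense subspace of $\Dens$. So $\Psi=0$, a contradiction. \qed

\section{Examples}\label{sec:examples}

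\subsection{Towers of covers}

Let $\Gamma_0<\mathrm{Isom}(X)^\circ$ be a cocompact lattice, with $X$ as in \eqref{eq:list}. Theorem~\ref{th:moment} applies without exception to every subgroup of finite index greater than $v(X)/\vol(\Gamma_0\backslash X)$. In particular, no walk on such a subgroup that discretizes Brownian motion has an exponential moment of order $a(X)$. For $X=\HH^n_\CC$, the table in Proposition~\ref{prop:rankone} gives
$$
v(X)=\binom{2n+1}{n}\vol(\CC\mathrm P^n).
$$

Suppose that $\Gamma$ is a cocompact lattice of covolume greater than $v(X)$. Suppose also that $\mu$ has a superexponential moment and that its support generates $\Gamma$ as a semigroup. By \cite[Theorem 4.1]{GT20}, singularity then implies the strict fundamental inequality $h(\mu)<Q\,\ell(\mu)$ between entropy and drift.

\subsection{Products of two hyperbolic planes}

For $G=\mathrm{PSL}_2(\R)\times\mathrm{PSL}_2(\R)$, the map $\Psi$ is explicit. The boundary is the torus $\mathbb T^2$. Let $F=\mathfrak{sl}_2(\CC)\otimes\mathfrak{sl}_2(\CC)$, viewed as a space of bivector fields on $\mathbb T^2$. Contracting a density with an element of $F$ gives a function $\sum c_{jl}e^{i(j\theta_1+l\theta_2)}$. Its part with $j,l\ge1$ is a vector of a holomorphic discrete series representation, with squared norm $\sum jl\,|c_{jl}|^2$. This defines an equivariant map $\Psi$.

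Since $2jl\le j^2+l^2$, the map $\Psi$ is bounded on $H^1(\mathbb T^2)\lambda\otimes F$. It does not vanish on $\lambda\otimes F$. The proof of Theorem~\ref{th:higher} therefore shows that no finitely supported walk on an infinite discrete subgroup of $G$ has a stationary density in $H^1(\mathbb T^2)$. In particular, no such density is Lipschitz.

\section{Concluding remarks and further questions}

The proof of Theorem~\ref{th:moment} uses only the smallest twist that reaches the discrete series. Larger twists give larger ratios of von Neumann dimensions, but \eqref{eq:critical} fails for them. For this reason we cannot exclude the finitely many lattices of small covolume.

\begin{question}
Does every cocompact lattice in $\mathrm{Isom}(X)^\circ$, for $X$ as in \eqref{eq:list}, have a finite exponent beyond which all hitting measures are singular? What is the optimal value of $a(X)$?
\end{question}

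Our method says nothing about groups without discrete series. We do not know whether this reflects a real difference.

\begin{question}
Can a cocompact lattice in $\mathrm{SO}^\circ(2n+1,1)$ carry a walk with all exponential moments and an absolutely continuous hitting measure? Does Theorem~\ref{th:higher} hold for $\mathrm{SL}_N(\R)$ with $N\ge3$?
\end{question}

In rank one, the gap between a smooth density and an integrable one is closed by Lemma~\ref{lem:sweep}. That lemma rests on the exponential length of detours around a ball, which fails in the presence of flats.

\begin{question}
Can the class $C^k$ in Theorem~\ref{th:higher} be replaced by the class of H\"older continuous functions?
\end{question}

\end{document}
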